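# Limits of closed nearly geodesic surfaces in finite-volume hyperbolic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^n$ be an oriented complete hyperbolic manifold of finite volume, with $n\ge3$. Let $\operatorname{Gr}M$ be its bundle of oriented tangent 2-planes. An immersion $f$ of a closed oriented surface induces a probability area measure $\nu(f)$ on $\operatorname{Gr}M$.

A sequence of immersions is *asymptotically geodesic* if the second fundamental forms tend uniformly to zero. For minimal surfaces in dimension 3, this is equivalent to being asymptotically Fuchsian [Ep, Se].

### Previous results

- For **closed 3-manifolds**, Al Assal [AA] proved that the limits of $\nu(f_i)$ are exactly the convex combinations of the volume measure and the area measures of totally geodesic surfaces. Equidistributing sequences had been constructed by Labourie [La] and Lowe–Neves [LN]. Al Assal asked about finite volume, escape of mass, and other Lie groups.
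- For **cusped 3-manifolds**, Kahn–Wright [KW] constructed closed nearly geodesic surfaces, extending Kahn–Marković [KM]. Jiang–Vargas Pallete [JV] showed that the volume measure is a limit. Al Assal–Lowe [AL] proved asymptotic density.
- For **closed manifolds with $n\ge4$**, surface subgroups exist by Hamenstädt [Ha] and Kahn–Rao [KR]. Jiang [Ji] proved invariance of limit measures.
- For **cusped manifolds with $n\ge4$**, Zariski dense surface subgroups are known in the arithmetic case [Do, EZ]. The existence of surface subgroups without parabolics in every such manifold is raised in [HRW].

### The new result

We determine the set of limits in all these cases.

Let $\mathcal Y$ be the set of immersed finite-volume totally geodesic submanifolds of dimension at least 3, including $M$. Let $\mathcal T$ be the set of oriented immersed finite-area totally geodesic surfaces. Both are taken up to commensurability. Write $\nu_Y$ and $\nu_T$ for the natural probability measures on their oriented tangent planes.

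Let $\partial M$ be the union of the cusp cross-sections. The cusps of $T\in\mathcal T$ define an integral class $[\partial T]\in H_1(\partial M;\mathbb R)$.

**Theorem 1.** *A measure $\nu$ on $\operatorname{Gr}M$ is the weak-\* limit of $\nu(f_i)$ for an asymptotically geodesic sequence of closed oriented surfaces if and only if*
$$\nu=\sum_{Y\in\mathcal Y}c_Y\nu_Y+\sum_{T\in\mathcal T}c_T\nu_T,\qquad c_Y,c_T\ge0,\qquad \sum c_Y+\sum c_T=1,\tag{1}$$
*and*
$$\sum_{T\in\mathcal T}\frac{c_T}{\operatorname{area}T}\,[\partial T]=0\quad\text{in }H_1(\partial M;\mathbb R).\tag{2}$$
*Every such $\nu$ is the limit of connected, minimal, $\pi_1$-injective surfaces whose groups are convex cocompact and Zariski dense in $\mathrm{SO}_0(n,1)$.*

For closed $M$, condition (2) is empty, so Al Assal's theorem holds in every dimension. For cusped $M$, no mass escapes, but the direct analogue of his theorem is false.

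For example, the Whitehead link complement contains a totally geodesic twice-punctured disc $T$ [Ad], which meets one cusp in a single longitude. Thus $\nu_T$ is not a limit. However, $\frac12(\nu_T+\nu_{\bar T})$ is a limit, where $\bar T$ has the opposite orientation.

Selberg's lemma gives the following consequence.

**Corollary.** *Every lattice in $\mathrm{SO}_0(n,1)$, $n\ge3$, contains a Zariski dense convex cocompact closed surface subgroup.*

### Method

Sections 3–8 prove a closing theorem: a nearly geodesic surface with convex boundary can be closed up at a cost linear in its boundary length. Section 9 uses (2) to cap off the cusps of totally geodesic surfaces.

Pants built from tripods, the unit shear and the use of mirror images come from [KM]. Wheels, umbrellas and their randomization are adapted from [KW]. Reading equidistribution from the centres of pants follows [La, AA]. The zigzag construction in Section 9 is a form of convex integration. We prove the versions of these constructions that we need.

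### Notation

Put $G=\mathrm{SO}_0(n,1)$, viewed as the frame bundle of $\mathbb H^n$. Give $X=\Gamma\backslash G$ Haar volume 1. Fix $o\in\mathbb H^2\subset\mathbb H^n$, with the corresponding commuting subgroups $H=\mathrm{SO}_0(2,1)$ and $L=\mathrm{SO}(n-2)$.

Let $a_t\in H$ translate along an oriented geodesic $\mathsf a$ through $o$. Its centralizer is $Z\cong\mathbb R\times\mathrm{SO}(n-1)$. Let $\sigma_t\in H$ be the half-turn about $a_{t/2}o$. Give $G$ a left-invariant metric that is invariant under conjugation by $\mathrm O(n)$, and let $B_r$ be the $r$-ball about the identity.

Fix an invariant family of horoballs at the cusps, at mutual distance at least 2. The *height* $\operatorname{ht}(p)$ is the depth of $p$ in a horoball, and is zero outside them. The structure of cusps gives
$$\operatorname{vol}\{\operatorname{ht}>s\}\le Ce^{-(n-1)s},\qquad \#\{\gamma\in\Gamma:d(p,\gamma q)\le t\}\le Ce^{(n-1)(t+\operatorname{ht}(q))}.\tag{3}$$
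Unless stated otherwise, $C$ and all implied constants depend only on $M$.

## 2. Necessity

Let $f_i:S_i\to M$ be asymptotically geodesic, with $\nu(f_i)\to\nu$.

**No mass escapes.** In a cusp, $\nabla^2\operatorname{ht}=d\operatorname{ht}^2-g_M$. Choose a smooth function $\psi$ equal to $e^{\operatorname{ht}/2}$ on $\{\operatorname{ht}\ge1\}$. On that set, for large $i$,
$$\Delta_{S_i}\psi=\tfrac12\psi\left(\tfrac32|\nabla^{S_i}\operatorname{ht}|^2-2+o(1)\right)\le-\psi/8.$$
Elsewhere $\Delta_{S_i}\psi$ is bounded. Its integral is zero, so $\int e^{\operatorname{ht}/2}\,d\nu(f_i)$ is bounded. Hence $\nu$ is a probability measure.

**The form (1).** The unit tangent bundle of $S_i$ maps to the bundle $X/L$ of orthonormal 2-frames. This map commutes with rotations. For bounded times, it intertwines the geodesic flow of $S_i$ with $a_t$ up to an error $o(1)$. Therefore $\nu$ is the projection of an $H$-invariant probability measure on $X$.

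By Ratner's theorem [Ra], each ergodic component is the invariant probability measure on a closed orbit of a connected group $H'\supset H$. We have
$$\mathfrak g=\mathfrak h\oplus\mathfrak l\oplus(\mathbb R^{2,1}\otimes\mathbb R^{n-2}).$$
So $\mathfrak h'=\mathfrak h\oplus\mathfrak l'\oplus(\mathbb R^{2,1}\otimes V)$, where $\mathfrak l'$ preserves $V$ and contains $\mathfrak{so}(V)$. Thus $H'$ is a standard $\mathrm{SO}_0(2+\dim V,1)$ times a compact group, and the component projects to some $\nu_Y$ or $\nu_T$. There are countably many of these, because each is determined, up to orientation, by a finitely generated subgroup of $\Gamma$.

**Condition (2).** Pull a closed 1-form on $\partial M$ back to the cusps and cut it off. This gives a form $\alpha$ on $M$ with $d\alpha$ compactly supported. Regard $d\alpha$ as a function on $\operatorname{Gr}M$.

By Stokes' theorem its integral against $\nu(f_i)$, and hence against $\nu$, is zero. Its integral against $\nu_Y$ is zero, because $\nu_Y$ is invariant under reversing orientations. Its integral against $\nu_T$ is $\langle\alpha,[\partial T]\rangle/\operatorname{area}T$. This proves (2), including absolute convergence. ∎

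## 3. Planar surfaces

For isometric embeddings $\phi,\psi:\mathbb H^2\to\mathbb H^n$, put
$$d_p(\phi,\psi)=\max_{d(p,z)\le1}d(\phi z,\psi z).$$
Killing fields grow at most like $e^{\text{distance}}$. Hence, when $d_p(\phi,\psi)\le1$,
$$d_q(\phi,\psi)\le Ce^{d(p,q)}d_p(\phi,\psi).\tag{4}$$

**Definition.** A *$\delta$-planar surface* is a compact oriented hyperbolic surface $\Sigma$ with convex, possibly empty, boundary. It may be disconnected. Each component, with universal cover $\widetilde\Sigma\subset\mathbb H^2$, carries:

- a *holonomy* homomorphism $\rho$ from its fundamental group to $\Gamma$;
- a Borel *field* of isometric embeddings $\Phi_p:\mathbb H^2\to\mathbb H^n$, for $p\in\widetilde\Sigma$, such that
$$\Phi_{\gamma p}=\rho(\gamma)\Phi_p\gamma^{-1},\qquad d_p(\Phi_p,\Phi_q)\le\delta\ \text{ whenever }d(p,q)\le1.$$

The height of $p$ is that of $\Phi_p(p)$. The measure $\nu(\Sigma)$ is the image of normalized area under $p\mapsto d\Phi_p(T_p\mathbb H^2)$.

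Finite covers and mirror images of planar surfaces are planar. We also use two other operations.

*Thickening.* Enlarge $\Sigma$ outwards by distance $W$, and extend $\Phi$ by nearest-point projection. By (4), the result is $O(e^W\delta)$-planar.

*Gluing.* We glue along boundary arcs or curves, using an element of $\Gamma$ to match the two fields. Along a closed curve, the holonomies must agree. Van Kampen's theorem supplies the new holonomy. Suppose that the parts are $\delta$-planar, the fields jump by at most $\delta$, and each unit segment crosses at most $N$ gluing curves. Then the result is $O((N+1)\delta)$-planar.

**Lemma 2.** *Let $S_i$ be closed connected $\delta_i$-planar surfaces with $\delta_i\to0$. For large $i$, their holonomies are induced by asymptotically geodesic minimal immersions $f_i$ with $\nu(f_i)-\nu(S_i)\to0$. These immersions are $\pi_1$-injective with convex cocompact image.*

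*Proof.* In the hyperboloid model each $\Phi_q$ is linear. Let $\chi$ be a smooth radial bump of integral 1. Let $F(p)$ be the normalization of
$$\int\chi(d(p,q))\,\Phi_q(p)\,dq.$$
The map $F$ is equivariant. On the unit ball about any $p$, it is $O(\delta_i)$-close to $\Phi_p$ in $C^4$.

The minimal surface equation for the normal graph of a section $\xi$ over $F$ has the form
$$(\Delta^\perp-2)\xi=O(\delta_i)+Q(\xi).$$
Here $Q(0)=0$, and $Q:C^{2,1/2}\to C^{0,1/2}$ is $O(\delta_i+r)$-Lipschitz on the $r$-ball. Norms are measured on unit balls in the universal cover. The maximum principle and Schauder estimates bound $(\Delta^\perp-2)^{-1}$ independently of the surface. The contraction principle gives a solution of size $O(\delta_i)$. This proves the first assertion.

Geodesics of the resulting surface map to curves of curvature $o(1)$, which are uniform quasigeodesics. So the lifted immersion is a quasi-isometric embedding. ∎

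## 4. Connections and bands

In Sections 4–8, $R$ is a large parameter and
$$h=A\log R.$$
The constant $A$ will be chosen large, depending only on $M$. **The constants $C$ do not depend on $A$**, although the required lower bound on $R$ does.

Let $t=R+O(1)$ and $r\in\{R^{-2},R^{-6}\}$. A *connection* from $x\in G$ to $y\in G$ is an element $\gamma\in\Gamma$ with
$$x^{-1}\gamma y\in B_r\sigma_tB_r.$$
Its *segment* is $[xo,\gamma yo]$.

Let $f$ be a probability density on $B_r$, obtained by rescaling a fixed smooth radial bump, and constant on $B_{r/2}$. Let $k$ be the density of $g\sigma_tg'$, where $g,g'$ are independent with density $f$.

**Lemma 3.**

(a) *We have $k\le R^Ce^{-(n-1)R}$ everywhere, and $k\ge R^{-C}e^{-(n-1)R}$ on $B_{r/4}\sigma_tB_{r/4}$.*

(b) *If $x,y$ have height at most $2h$, then $\left|\sum_\gamma k(x^{-1}\gamma y)-1\right|\le e^{-2h}$.*

(c) *If $x,y$ have height at most $s\le h$, then at least $R^{-C}e^{(n-1)R}$ connections have segments of height at most $s+C\log R$.*

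We call the connections in (c) *low*.

*Proof.* (a) Use $k(u)=\int f(g)f(\sigma_tg^{-1}u)\,dg$. The Bowen ball $B_\varepsilon\cap\sigma_tB_\varepsilon\sigma_t$ has volume comparable to $\varepsilon^{\dim G}e^{-(n-1)t}$. This gives both bounds.

(b) Exponential mixing [KlM, §3] provides $q>0$ and $l$ such that smooth compactly supported functions on $X$ satisfy
$$\left|\int\psi_1(g)\psi_2(ga_t)\,dg-\int\psi_1\int\psi_2\right|\le Ce^{-qt}\|\psi_1\|_{C^l}\|\psi_2\|_{C^l}.$$
Put $\psi_x(\Gamma g)=\sum_\gamma f(x^{-1}\gamma g)$. By unfolding, the sum in (b) equals $\int\psi_x(g)\psi_y(g\sigma_t)\,dg$. By (3), the norms are at most $R^Ce^{2(n-1)h}$, which is polynomial in $R$. Since $\sigma_t=a_t\sigma_0$, (b) follows.

(c) By (a) and (b), there are at least $R^{-C}e^{(n-1)R}$ connections. We count those whose maximal height lies in $[j,j+1)$, where $j\ge s+1$. Let $\mathcal H$ be the horoball in which that height is attained.

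Suppose that the segment starts outside $\mathcal H$ and enters it at a time in $[t_1,t_1+1)$.

- The entry point lies in one of $O(e^{(n-1)t_1})$ unit balls.
- The segment descends through height $s$ after a further time $2j-s+O(1)$. Given the first ball, it does so in one of $O(e^{(n-1)(j-s)})$ unit balls.
- By (3), there are then $O(e^{(n-1)(t-t_1-2j+2s)})$ possible endpoints.

Multiplying and summing over $t_1$ gives $O(Re^{(n-1)(R+s-j)})$. The sum over $j\ge s+C'\log R$ is negligible for large $C'$. The same argument applies if the segment ends outside $\mathcal H$.

Finally, only $O(e^{(n-1)(s+t/2)})$ segments have both endpoints in one horoball. This is also negligible. ∎

### Attaching bands

Fix a large absolute constant $D_0$. A *rim* is a boundary component obtained by thickening a convex surface, or one side of a closed geodesic, by at least $D_0$. Its curvature lies in $[\tanh D_0,\coth D_0]$. On bounded scales it is therefore $C^1$-close to a horocycle.

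Let $\Sigma$ be $\delta$-planar. Suppose that each boundary component is a geodesic or a rim of height at most $s\le h$. Make the following choices.

1. Choose points $p_i$ along the rims, with consecutive spacings in $[\frac12,1]$, and pair them off.
2. Let $u_i\in H$ be the outward frame at a lift of $p_i$. Choose $x_i\in G$ extending $\Phi_{p_i}\circ u_i$.
3. For each pair $\{i,j\}$, choose a low connection $\gamma$ from $x_i$ to $x_j$, with $r=R^{-6}$.

**Lemma 4.** *These choices give an $O(\delta+R^{-6})$-planar surface $\Sigma'\supset\Sigma$ with geodesic boundary, obtained by adding a band for each pair. Each band adds area $O(1)$ and boundary length $O(R)$. The new boundary has height at most $s+C\log R$. Two boundary lifts at distance less than an absolute constant $c_0$ lie on opposite sides of one band.*

*Proof.* Extend $\Sigma$ outwards indefinitely across its rims. From each $p_i$ draw an outward normal *spoke* of length $t/2$. Remove the half-plane beyond the perpendicular line through its tip. These half-planes are disjoint. Glue their boundary lines in pairs, matching tips and respecting the orientation.

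Join consecutive tips by geodesic chords. In the upper half-plane, a rim is locally close to $y=1$, and the spokes run almost vertically downwards. The chords are close to semicircles with radii in $[\frac14,\frac12]$. So they have length $t+O(1)$, stay at distance at least $\frac12$ from $\Sigma$, and meet the spokes at angles $O(e^{-t/2})$.

After gluing, the chords form broken geodesics, one around each end. Each is $O(e^{-t/2})$-close to a closed geodesic. Cut along these closed geodesics to obtain $\Sigma'$.

Assign each added point to its nearest spoke. For a pair $\{i,j\}$, write $x_i^{-1}\gamma x_j=g\sigma_tg'$ with $g,g'\in B_r$. On the corresponding band use the constant field
$$x_igu_i^{-1}|_{\mathbb H^2}.$$
It agrees within $O(r)$ with the old field at one end, and with its $\gamma$-translate at the other. A unit segment outside $\Sigma$ either stays in one band or lies within $O(1)$ of $\Sigma$. This proves planarity. The height bound follows from Lemma 3(c), and the area and length bounds follow from the description of the chords.

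An arc between distinct boundary lifts must meet $\Sigma$ or a spoke, since their union is a deformation retract. A sufficiently short such arc misses $\Sigma$ and meets only one band's spokes. ∎

For the last assertion, and whenever we use it, any old geodesic boundary is the core of a collar of width at least $D_0$.

## 5. Ports and pieces

Say that $\gamma\in\Gamma$ has *defect* $\varepsilon\le1$ if
$$\gamma=ga_{2R}zg^{-1},\qquad z\in Z,\quad d(z,1)=\varepsilon.$$
A *port* is the $\Gamma$-conjugacy class of a pair $b=(\gamma,v)$, where $v$ is a unit normal vector to the axis of $\gamma$. Its height is the maximal height on that axis. Let $\phi_b$ be the isometric embedding that takes $\mathsf a$ to the oriented axis and the left normal at $o$ to $v$.

The ports with a given $\gamma$ form a *fibre* $F$. This is the quotient of $\mathbb R\times S^{n-2}$ by the centralizer $C_\Gamma(\gamma)$. It is connected, has diameter and volume $O(R)$, and has injectivity radius bounded below. Let $\lambda_F$ be its normalized volume.

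Let $\mathcal P$ be the set of ports of height at most $h$ and defect at most $C_0R^{-2}$. The constant $C_0$ is fixed in Section 7. The set $\mathcal P$ is a finite union of fibres. Call one of these fibres *fine* if its defect is at most $R^{-5/2}$.

Define two isometric involutions of $\mathcal P$ by
$$\iota(\gamma,v)=(\gamma^{-1},v),\qquad \tau(\gamma,v)=(\gamma^{-1},-v'),$$
where $v'$ is the parallel transport of $v$ by distance 1 along the oriented axis. Then $\phi_{\tau b}=\phi_b\circ\sigma_1$.

A *cuff* is a boundary geodesic of length $2R$ with a marked point. Place a lift along $\mathsf a$, with the surface on the left and the marked point at $o$. The cuff *fits* $b=(\gamma,v)$ with error $\varepsilon$ if, for a representative of $b$,
$$\rho(a_{2R})=\gamma,\qquad d_p(\Phi_p,\phi_b)\le\varepsilon\quad\text{for }p\in\mathsf a,\ d(p,o)\le2R.$$
Its mirror image then fits $\iota b$.

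We use the Anosov closing lemma for the frame flow in the following standard form.

> **(CL)** Suppose that $\varepsilon$ is small, $d(x_0a_R,x_1)\le\varepsilon$ and $d(x_1a_R,\gamma x_0)\le\varepsilon$. Then $\gamma=ga_{2R}zg^{-1}$ with $z\in Z\cap B_{C\varepsilon}$, and $d(ga_{jR+u},x_ja_u)\le C\varepsilon$ for $j=0,1$ and $0\le u\le R$.

A *piece* is an $R^{-3/2}$-planar surface whose boundary components are cuffs. Each cuff is labelled by a port in $\mathcal P$ that it fits with error $R^{-3/2}$. We also require, with $c_0<1$ a small absolute constant:

> **(T)** If two boundary lifts are at distance less than $c_0$, then their common perpendicular has length at least $c_0e^{-R/2}$. Its feet are at distance $R/2$ modulo $R$ from the marked points.

**Lemma 5.** *Suppose that the cuffs of finitely many pieces are paired, and that paired labels satisfy $d(\tau b,b')\le8R^{-2}$. Then the pieces glue to a closed $O(R^{-1/2})$-planar surface.*

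*Proof.* Glue by $\sigma_1$, so that the marked points are sheared by 1. The holonomies agree, and the fields jump by $O(R^{-3/2})$. It suffices to show that a segment of small fixed length $c_1$ crosses $O(R)$ cuffs. We use the drift argument of [KM].

Let the segment cross lifts $g_0,g_1,\ldots$ at points $p_0,p_1,\ldots$, and put $\varepsilon_i=d(p_i,p_{i+1})$. Orient $g_i$ as boundary of the piece being entered. Let $t_i$ and $t_i'$ be the coordinates of $p_i$ and $p_{i+1}$, measured from the feet of the common perpendicular of $g_i$ and $g_{i+1}$. If that perpendicular has length $l_i$, then
$$\sinh l_i\cosh t_i\le\sinh\varepsilon_i,\qquad |t_i'-t_i|\le\varepsilon_i.$$
By (T), $|t_i|\le R/2-2$ when $c_1$ is small. The shear gives $t_{i+1}\equiv t_i'+1\pmod R$, and these bounds force equality. Thus $t_{i+1}\ge t_i+1-\varepsilon_i$. Since $\sum\varepsilon_i\le c_1$, there are $O(R)$ crossings. ∎

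## 6. Wheels and umbrellas

A *collar* is a planar annulus bounded by a closed geodesic, called its *core*, and an equidistant rim.

**Lemma 6 (wheels).** *Take two $O(R^{-3})$-planar collars with the same core length $\ell\ge1$ and the same width $W\ge3\log R$. Suppose that their rims have height at most $s\le h$. They can be joined into a random connected $O(R^{-3})$-planar surface, with finitely many equally likely outcomes, such that:*

(a) *Its area is $O(\ell e^W)$. Its boundary consists of the two cores and $O(\ell e^W)$ new cuffs, and (T) holds.*

(b) *Each new cuff fits, with error $O(R^{-3})$, a port of defect $O(R^{-3})$ and height at most $s+C\log R$.*

(c) *The probability that a given new cuff has its port in a given fibre is at most $R^Ce^{2(n-1)(s-R)}$.*

(d) *Some outcome has Zariski dense holonomy.*

*Proof.* (a) Put $N=\lceil\ell\cosh W\rceil$ equally spaced points on each rim. Apply Lemma 4, pairing point $i$ of the first rim with point $-i$ of the second.

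The lines through consecutive tips are at distance $t+O(1)$. By continuity we can choose $t=R+O(1)$ so that this distance is exactly $R$. By symmetry, their common perpendiculars join in pairs to form the $N$ new boundary geodesics, each of length $2R$. Mark each at the midpoint of one perpendicular.

Let $l$ be the length of the seam between adjacent new cuffs. The right-angled pentagon formula gives
$$\sinh(l/2)\sinh(R/2)=\cosh(\ell/2N).$$
Together with the last assertion of Lemma 4, this proves (T).

(b) We choose the frames $x_i$ coherently. Going around a rim, we can successively arrange
$$d(x_iu_i^{-1}u_{i+1},x_{i+1})=O(R^{-3}).$$
After a full turn, the discrepancy is an element of the compact connected group $L$. Distribute it evenly over the $N\ge R^3/2$ steps. The estimate then holds cyclically.

Each new cuff follows two bands, for length $R$ each. The fields on these bands are restrictions of elements of $G$ that agree within $O(R^{-3})$ at both junctions. Now apply (CL).

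(c) Choose the low connections independently and uniformly. Consider two consecutive connections $\gamma_1,\gamma_2$, using adjacent lifts of their end frames. Let the first have segment $[p,\gamma_1q]$. Up to inversion, the cuff element is $\gamma_1\gamma_2^{-1}$, and its axis passes within $O(1)$ of $p$ and $\gamma_1q$.

Suppose that $\gamma_1\gamma_2^{-1}=\alpha^{-1}\gamma\alpha$ for a prescribed $\gamma$. After multiplying $\alpha$ by a power of $\gamma$, both $\alpha p$ and $\alpha\gamma_1q$ lie within $O(1)$ of a fixed segment of length $O(R)$. By (3), there are $O(R^2e^{2(n-1)s})$ possibilities for these two points. They determine $\alpha,\gamma_1,\gamma_2$. Divide by the square of the lower bound in Lemma 3(c).

(d) Choose the connections successively along a lift of the first rim. Suppose that the cuff axes obtained so far span a proper totally geodesic subspace $V$. By (3), only $O(e^{(n-2)R+(n-1)s})$ choices for the next connection end within $O(1)$ of $V$. So we can choose a low connection for which the next axis is not contained in $V$.

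After at most $n$ steps, the axes span $\mathbb H^n$. The holonomy group is then nonelementary and preserves no proper totally geodesic subspace. Such a group is Zariski dense [CG]. ∎

**Lemma 7.** *Let $b\in\mathcal P$ have height at most $s$, where $6\log R\le s\le h$. There is an $O(R^{-3})$-planar collar of width $W=s/2$ whose core fits $b$ with error $O(R^{-2})$ and whose rim has height at most $s/2+9\log R$.*

*Proof.* Let $g\in G$ extend $\phi_b$. Write $g^{-1}\gamma g=a_{2R}\exp(2R\xi)$, with $\xi\in\operatorname{Lie}Z$ and $|\xi|=O(R^{-3})$. For a point $p$ projecting to $a_uo\in\mathsf a$, set
$$\Phi_p=g\exp(u\xi)\kappa|_{\mathbb H^2}.$$
Here $\kappa\in\mathrm{SO}(n-1)\cap B_{R^{-2}}$ is still to be chosen.

This field is equivariant and fits $b$ as required. At distance $D$ from $\mathsf a$, the Killing field $\xi$ has size $O(e^D|\xi|)$, while $|\nabla u|=O(e^{-D})$. So the collar is $O(R^{-3})$-planar.

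In one period, the axis of $\gamma$ makes $O(R)$ excursions into horoballs. Choose $\kappa$ so that, at the summit of each excursion, the normal into the collar makes an angle at least $R^{-4}$ with the upward vertical. This is possible because $O(R)$ balls of radius $R^{-4}$ cannot cover a ball of radius comparable to $R^{-2}$ in $S^{n-2}$.

At distance $u$ from a summit, the upward unit vector has a component of size $\tanh u$ along the axis. Hence the angle $\theta$ between the normal and the upward vertical is at least $cR^{-4}$ throughout the excursion.

A rim point lies at distance $W$ along one of these normals. If the normal starts outside the horoball containing that point, the height is at most $W$. Otherwise the height is at most
$$s-\log(\cosh W-\cos\theta\sinh W)\le s-W+\log\frac2{1-\cos\theta}\le s/2+9\log R.\qquad∎$$

**Lemma 8 (umbrellas).** *For every $b\in\mathcal P$ there are an integer $q\ge1$ and a piece $U_b$ with the following properties.*

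- *It has $q$ root cuffs, which fit $b$ and are cores of collars from Lemma 7.*
- *Its area is at most $qR^Ce^h$.*
- *All its other cuffs have ports in fine fibres. If $\mu_b$ is $1/q$ times the counting measure of those ports, then every fibre satisfies*
$$\mu_b(F)\le R^Ce^{3h/2}e^{-2(n-1)R}.\tag{5}$$

*Proof.* Apply Lemma 6 to two copies of the collar from Lemma 7. This turns a port of height at most $s$ into $O(Re^{s/2})$ ports of height at most $s/2+C_1\log R$. We may take $C_1\ge9$ and $A\ge2C_1$. Put
$$s_0=h,\qquad s_{j+1}=s_j/2+C_1\log R.$$
Fix $J$ with $2(n-1)2^{-J}\le\frac12$.

Start with the random wheel on $b$, giving each outcome half its probability as weight. For each new port $b'$, add the random wheel on $\tau b'$, with weights chosen so that its cores exactly match that cuff. Perform $J$ generations in all. The weights are rational, so we can clear denominators and glue.

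Every gluing curve has a wide collar on one side. The result is therefore $O(R^{-2})$-planar, and it satisfies (T).

Per root cuff, the area and the number of final cuffs are at most
$$R^C\prod_{j<J}e^{s_j/2}\le R^{C'}e^h.$$
Also $e^{2(n-1)s_J}\le R^Ce^{h/2}$. Lemma 6(c), applied to the last generation, now gives (5). ∎

We always give $U_b$ the weight $1/q$, so that its root has total weight 1. Condition (T) places no restriction on the marked points of root cuffs.

## 7. Closing up pieces

**Proposition 9.** *If $A$ is sufficiently large, the following hold for all large $R$.*

(a) *There is a closed, possibly disconnected, $O(R^{-1/2})$-planar surface $S_R$, and $\nu(S_R)\to\nu_M$ as $R\to\infty$.*

(b) *There is $K_R$ with the following property. For every piece $P$, some number $m\ge1$ of copies of $P$ glue with other pieces to a closed $O(R^{-1/2})$-planar surface. The other pieces have total area at most $mK_R\cdot\#\{\text{cuffs of }P\}$.*

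*Proof.*

**Step 1: pants.** Consider the hyperbolic pair of pants with three cuffs of length $2R$. Its seams have length $l$ with $\sinh(l/2)\sinh(R/2)=\frac12$. The centres of its two hexagons are joined by three legs of length $t=R+O(1)$, meeting at angles $2\pi/3$. Mark each cuff at the point nearest the first centre. Then (T) holds.

Use this $t$ and $r=R^{-2}$ to define $k$. Let $\omega\in H$ be rotation by $2\pi/3$ about $o$. Consider $\Gamma$-orbits of tuples $(x,y_0,y_1,y_2)\in G^4$ with $y_1,y_2\in\Gamma y_0$. Give them Haar measure in $(x,y_0)$, counting measure in $(y_1,y_2)$, and the weight $k_0k_1k_2$, where
$$k_j=k(\omega^{-j}x^{-1}y_j\omega^{-j}).$$

A tuple of positive weight gives three connections. Putting a constant field along each leg, as in Lemma 4, makes the pair of pants $O(r)$-planar.

The cuff between legs 0 and 1 has holonomy $\gamma=y_1y_0^{-1}$. Let $v$ be the unit normal from its axis towards $xo$. The point $xo$ is at distance comparable to 1 from the axis. By (CL), the cuff fits $(\gamma,v)$ with error $O(r)$, and the defect is at most $C_0R^{-2}$. This fixes $C_0$. Label the other cuffs by cyclic symmetry.

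**Step 2: a symmetric measure.** The port just defined depends only on $(x,y_0,y_1)$. Let $\mu_*$ be the image of the measure with weight $k_0k_1$ on these triples, restricted to $\mathcal P$. Over the fibre of $\gamma$, it is the image of
$$k(x^{-1}y)\,k(\omega^{-1}x^{-1}\gamma y\omega^{-1})\,dx\,dy\quad\text{on }C_\Gamma(\gamma)\backslash G^2.\tag{6}$$

Let $\zeta$ be the isometry of $\mathbb H^n$ that translates by 1 along the axis and acts as $-I$ on its normal space. It commutes with $C_\Gamma(\gamma)$. If $\zeta$ reverses orientation, let $\zeta_0$ be a reflection fixing $\mathbb H^2$ pointwise. Otherwise let $\zeta_0=1$.

The element $\zeta_0$ commutes with $H$, and conjugation by it preserves $k$. So $(x,y)\mapsto(\zeta x\zeta_0,\zeta y\zeta_0)$ preserves (6). On ports it induces $\iota\tau$. Therefore
$$\mu_*\text{ is invariant under }\iota\tau.\tag{7}$$

Next, every fine fibre satisfies
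$$\mu_*|_F\ge R^{-C}e^{-2(n-1)R}\lambda_F.\tag{8}$$
To see this, let $u,u'\in H$ be the two centre frames of the model pants, with the cuff in standard position. The frame $u$ stays in a bounded set. Let $g$ be any frame along the oriented axis of $\gamma$.

Suppose that $x\in guB_{r/8}$ and $y\in gu'B_{r/8}$. Since the defect is $o(r)$, both arguments of $k$ in (6) lie in $B_{r/4}\sigma_tB_{r/4}$. Apply Lemma 3(a) and integrate over $y$. As $g$ varies, the allowed frames $x$ form a set invariant under the full stabilizer in $G$ of the oriented axis. Haar measure on this set therefore projects to a multiple of $\lambda_F$, and the multiple is at least $R^{-C}$. This proves (8).

**Step 3: the deficit.** Restrict the measure on pants to those whose three ports have height at most $h$. Multiply it by $\frac13(1-e^{-2h})$, and call the result $\Pi$. Let $\partial\Pi$ be the resulting measure on ports, counting all three cuffs.

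Summing over $y_2$ and using Lemma 3(b) gives
$$\partial\Pi\le\mu_*,\qquad \mu_*(\mathcal P)\le1+O(e^{-2h}).$$

By (3) and Lemma 3(b), the tuples whose centres have height at most $h$ have weight at least $1-O(e^{-2h})$. If such a tuple is discarded, one of its legs rises above $h-O(1)$. Sum over the other two legs using Lemma 3(b). The remaining leg is within $O(1)$ of a Haar-distributed orbit segment of length $t$. By (3), the discarded weight is $O(Re^{-(n-1)h})$.

Since $n\ge3$, the deficit $\mu_{\rm def}=\mu_*-\partial\Pi$ has mass $O(Re^{-2h})$.

Choose a finite $\iota$-invariant Borel partition of $\mathcal P$ into *cells* $Q$. Each cell should lie in one fibre and have diameter at most $R^{-2}$. Pick $b_Q\in Q$, and add the umbrella $U_{b_Q}$ with weight $\mu_{\rm def}(Q)$.

The added area is at most $R^Ce^{-h}$. The total boundary now has the same cell masses as $\mu_*+\mu'$, where $\mu'$ is supported on fine fibres. By (5),
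$$\mu'(F)\le R^Ce^{-h/2}e^{-2(n-1)R}.\tag{9}$$

**Step 4: absorption.** Write $\mu_1\approx\mu_2$ if the two measures have a coupling that moves points by at most $3R^{-2}$ within fibres. We claim that, for any measure $\mu$ on $F$,
$$c\lambda_F+\mu\approx(c+\mu(F))\lambda_F\qquad\text{whenever }c\ge R^C\mu(F).\tag{10}$$

Let $\lambda_v$ be normalized volume on the $R^{-2}$-ball about $v$, and let $[v]$ be the point mass. Join $v=v_0$ to any $v'=v_l$ by $l\le R^C$ steps of length at most $R^{-2}$. Then
$$[v]+\lambda_{v_1}+\dots+\lambda_{v_{l-1}}\approx\lambda_{v_1}+\dots+\lambda_{v_l}.$$
The common terms sum to at most $R^C\lambda_F$. Hence $[v]+R^C\lambda_F\approx\lambda_{v'}+R^C\lambda_F$. All the balls have equal volume, so averaging over $v'$ replaces $\lambda_{v'}$ by $\lambda_F$. Integrating over $v$ proves (10).

Now choose $A$ so large that $R^Ce^{-h}\to0$ and that (8) and (9) allow (10) to be applied to $2\mu'$. Then
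$$\mu_*+\mu'\approx\mu^\sharp:=\mu_*+\sum_F\mu'(F)\lambda_F.$$
By (7), $\iota\mu^\sharp=\tau\mu^\sharp$. Consequently, $\mu_*+\mu'$ and $\iota(\mu_*+\mu')$ have a coupling supported on pairs with $d(\tau b,b')\le6R^{-2}$.

**Step 5: finite gluing.** Call two cells *compatible* if they contain such a pair. A finite weighted family of pieces has a boundary vector, which records the weight of cuffs in each cell. Call the family *closable* if this vector is a nonnegative combination of the vectors $\mathbf e_Q+\mathbf e_{Q'}$ for compatible cells.

This condition is a homogeneous linear system with integer coefficients. Any nonnegative solution can be approximated by rational solutions with the same support. After clearing denominators, Lemma 5 gives a closed surface.

Sort the pants into finitely many classes. Use the cells of their three ports, and the positions of $\Gamma x$ and $\Gamma y_0$ in an arbitrarily fine partition of the relevant compact subset of $X$. Replace each class by one representative carrying its total weight. By Step 4, these pants, the umbrellas and all their mirror images form a closable family.

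By Step 3, the distribution of each centre frame under $3\Pi$ tends to Haar measure in total variation. All but $O(e^{-D})$ of a hexagon's area lies within distance $D$ of its centre. There, its tangent planes are within $O(e^Dr)$ of those given by fixed right $H$-translates of the centre frame. Haar measure is invariant under these translations. So the area measure of the pants tends to $\nu_M$. The same holds for their mirror images, and the umbrellas have negligible area. This proves (a).

**Step 6: a prescribed piece.** Give $P$ a small weight $\varepsilon$. For each of its cuffs, with port $b$, add $\varepsilon U_{\tau b}$. Its roots match that cuff.

Add the mirror images too. In the mirror of $U_{\tau b}$, move the root markings by distance 2, so that the roots fit $\tau\iota b$ instead of $\iota\tau b$. They then match the mirror of $P$.

For small $\varepsilon$, the remaining cuffs are absorbed together with $\mu'$ in Step 4. Thus every piece occurs with positive weight in a closable family.

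To obtain a uniform bound, choose pieces $P_1,\dots,P_l$ whose boundary vectors form a basis for the span of all boundary vectors of pieces. Choose rational families $\mathcal F_j$ such that $P_j+\mathcal F_j$ is closable. For any $P$, write
$$\partial P=\sum c_j\,\partial P_j.$$
The $c_j$ are rational. They are bounded by the number of cuffs of $P$ times a constant depending on $R$. The family
$$P+\sum_{c_j>0}c_j\mathcal F_j+\sum_{c_j<0}|c_j|P_j$$
has boundary vector $\sum_{c_j>0}c_j\,\partial(P_j+\mathcal F_j)$, so it is closable. This proves (b). ∎

## 8. The closing theorem

Call a planar surface *$h_0$-admissible* if every component has boundary, and every boundary component has length at least 1 and height at most $h_0$. Write $|\partial\Sigma|$ for boundary length and $\|\cdot\|$ for total variation.

**Theorem 10.** *For every $h_0$ and $\varepsilon>0$ there are $\delta>0$ and $K$ with the following property. Every $h_0$-admissible $\delta$-planar surface $\Sigma$ gives a closed connected $\varepsilon$-planar surface $S$, with Zariski dense holonomy, such that*
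$$\|\nu(S)-\nu(\Sigma)\|\le K\frac{|\partial\Sigma|}{\operatorname{area}\Sigma}.$$

*Proof.* Take $R$ large in terms of $h_0$ and $\varepsilon$, and put $\delta=R^{-6}$.

Thicken $\Sigma$ by $D_0$. Since each boundary component has length at least 1, the added area and the total rim length are $O(|\partial\Sigma|)$. The rims have height at most $\log R$.

Apply Lemma 4 with a pairing that links all the components. This gives a connected $O(R^{-6})$-planar surface $\Sigma_1$ with geodesic boundary of height at most $C\log R$.

Take two copies of $\Sigma_1$, with the same orientation, and thicken each by $3\log R$. The resulting collars are $O(R^{-3})$-planar. Join each collar to its twin by Lemma 6, choosing a Zariski dense outcome.

The new ports have height at most $C\log R$, which is at most $h$ when $A$ is large. We therefore obtain a connected piece $P$ containing two copies of $\Sigma$. Its remaining area and its number of cuffs are at most $C_R|\partial\Sigma|$.

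Apply Proposition 9(b). In some component containing copies of $P$, the added area per copy is at most the average. Take $S$ to be that component. ∎

The next lemma lets us use closed surfaces as input.

**Lemma 11.** *There is an absolute constant $h_*$ with the following property. Let $S$ be closed and $\delta$-planar, with $\delta$ small. For every $\eta>0$ there is an $h_*$-admissible $\delta$-planar surface $\Sigma$ with $\nu(\Sigma)=\nu(S)$ and $|\partial\Sigma|\le\eta\operatorname{area}\Sigma$.*

*Proof.* We first find a closed geodesic of bounded height in each component.

Fix a large absolute constant $t_0$. Given a point $p$ and a direction at $p$, consider the endpoints of the segments of length $t_0$ whose directions are within $\pi/4$ of the given one. Put $s=\max(0,\operatorname{ht}(p)-2)$.

Suppose that $\Phi_p$ sends all these endpoints above height $s$. By connectedness, their images lie in one horoball. The chord between the two extreme images has length $2t_0-O(1)$, so its midpoint has height at least $s+t_0-O(1)$. But that midpoint is within $O(1)$ of $\Phi_p(p)$. This is impossible for large $t_0$.

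For small $\delta$, some endpoint therefore has height at most $\max(1,\operatorname{ht}(p)-1)$. Iterating gives a broken geodesic that is a uniform quasigeodesic and eventually has bounded height. Straighten it. Recurrence and the closing lemma in the compact surface $S$ give a closed geodesic of height at most $h_*$.

Take a power of this geodesic with length at least 1. By Scott's theorem [Sc], it lifts to a simple closed curve in a finite cover. After a further double cover, we may assume that the curve is nonseparating.

Cut along it, and glue many copies of the result in a chain. The area grows while the boundary stays fixed. Finally, take disjoint copies so that all components of $S$ are covered with the same total degree. ∎

## 9. Capping cusped totally geodesic surfaces

**Proposition 12.** *Let $T$ be a finite disjoint union of noncompact members of $\mathcal T$, with repetitions allowed, such that $[\partial T]=0$. For every $\theta>0$ there is $h_0$ with the following property. For all $\delta,\eta>0$ there is an $h_0$-admissible $\delta$-planar surface $\Sigma$ with*
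$$|\partial\Sigma|\le\eta\operatorname{area}\Sigma,\qquad\|\nu(\Sigma)-\nu_T\|\le\theta.$$

We replace the cusps of $T$ by large, nearly geodesic discs. Their boundaries must run mostly in the finitely many cusp directions of $T$. We first construct these boundary curves.

### Nearly straight curves with prescribed directions

Put $E=\mathbb R^{n-1}$, and let $\delta$ be small. Consider injective piecewise affine maps $\beta:\mathbb R\to E$ with finitely many breakpoints, satisfying $\beta(t)=tu$ outside $[0,1]$ for some $u\ne0$. Let $\beta_{a,b}$ be the affine map agreeing with $\beta$ at $a$ and $b$. Call $\beta$ *$\delta$-straight* if
$$\sup_{a<b}\ \sup_{t\in[a,b]}\frac{|\beta(t)-\beta_{a,b}(t)|}{|\beta(b)-\beta(a)|}<\delta.$$

This condition has the following stability property.

> **(P)** Let $I\subset(0,1)$ be compact and contain no breakpoint of a $\delta$-straight map $\beta$. Suppose that $\zeta$ is piecewise affine and supported in $I$, with $|\zeta'|\le\delta|\beta'|/4$. If $\|\zeta\|_\infty$ is small enough in terms of $\beta$ and $I$, then $\beta+\zeta$ is $\delta$-straight.

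Indeed, a short interval meeting $I$ lies in one affine piece of $\beta$, where the derivative bound suffices. On longer intervals, $|\beta(b)-\beta(a)|$ is bounded below, so the uniform bound suffices.

**Lemma 13.** *Let $w_1,\dots,w_l\in E\setminus\{0\}$ have sum zero, and let $\eta>0$ be small. There is a $\delta$-straight map $\beta$ with $|u|\le\eta$ and $|\beta'|\le\max|w_j|+1$ that has the following property. There are disjoint finite unions of compact intervals $I_j\subset(0,1)$, containing no breakpoints, such that*
$$|I_j|\ge1/l-\eta,\qquad \beta'=w_j'\text{ on }I_j,\qquad |w_j'-w_j|\le\eta.$$

*Proof.* Choose generic vectors $w_j'$ near $w_j$, and put
$$u_j=\frac{w_j'+\dots+w_l'}{l-j+1}.$$
For $j<l$, the point $u_j$ divides the segment $[w_j',u_{j+1}]$ in a rational ratio. Since $\dim E\ge2$, these segments miss zero. Start with $\beta(t)=tu_1$.

Subdivide $[w_1',u_2]$ into a fine regular grid containing $u_1$, with step vector $\xi$. Consider an affine piece in $[0,1]$ whose slope $v$ is an interior grid point. By (P), we can replace almost all of it by a sufficiently rapid zigzag with slopes $v+\xi$ and $v-\xi$, in equal proportions.

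Repeating this operation simulates the simple random walk on the grid, stopped at the endpoints. After finitely many steps, the slopes $w_1'$ and $u_2$ occupy proportions arbitrarily close to $1/l$ and $(l-1)/l$.

Apply the same procedure to the pieces of slope $u_2$, using the segment $[w_2',u_3]$, and continue. ∎

### Proof of Proposition 12

Fix an ideal triangulation of $T$. Choose $h_1$ so large that $T\cap\{\operatorname{ht}>h_1\}$ consists of standard cusp neighbourhoods which meet edges only in their vertical ends. We also require their total area $\ell_0$ to be at most $\theta\operatorname{area}(T)/10$. Let $T_0$ be their complement. Its boundary has length $\ell_0$.

In this proof, implied constants may depend on $T$, $h_1$ and $\delta$, except that those in $O(\delta)$ are absolute. None depends on $\eta$ or on the integers $d,m$ below. We take $\eta\ll\delta$. It suffices to obtain planarity $O(\delta)$, boundary ratio $O(\eta)$, and a height bound independent of $\delta$ and $\eta$.

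**Step 1: prepare $T$.** By residual finiteness, there is a cover of $T$ that unwraps every cusp at least $1/\eta$ times. Choose it to have the same degree $d$ over each component. It has $O(\eta d)$ cusps.

Cut the corresponding cover of $T_0$ along $O(\eta d)$ edges, chosen to meet every boundary circle.

In $\mathbb H^2$, a cut edge joins two disjoint horodiscs. On each side of the cut, attach the quadrilateral bounded by the edge, the two horocycles and their common tangent geodesic beyond the cut. Extend the totally geodesic immersion over these quadrilaterals.

Call the resulting surface $T_1$. Its boundary alternates between horocyclic arcs and geodesic segments, which meet at angle zero. There are $O(\eta d)$ of each.

- The horocyclic arcs have total length $d\ell_0+O(\eta d)$.
- The geodesic segments have length at least $\operatorname{arccosh}3>1$. Their lengths and heights are bounded in terms of $T$ and $h_1$.

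Take $m$ copies of $T_1$, where $m$ is large and sufficiently divisible. We will glue a disc to the horocyclic arcs in each cusp of $M$ that $T$ enters.

**Step 2: place the arcs on a curve.** Fix such a cusp. Use coordinates $E\times(0,\infty)$ in which height $h_1$ is the level $E\times\{1\}$. Let $\Theta$ be the finite linear holonomy group of the cusp.

Orient the boundary circles of $T_0$ so that the removed cusps lie on their left. Each circle in this cusp lifts to a line in $E$, with a displacement vector for one period. List all $\Theta$-images of these vectors, with multiplicity, as $w_1,\dots,w_l$.

Parallel 1-forms represent the first cohomology of a compact flat manifold. Therefore $[\partial T]=0$ gives
$$w_1+\dots+w_l=0.$$
Let $\beta$ be the curve from Lemma 13.

Lift the arcs of our $m$ copies of $T_1$ to $E$, using each element of $\Theta$ equally often. The arcs assigned to $w_j$ are parallel to $w_j$ and have total length
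$$\frac{md}{|\Theta|}\bigl(|w_j|+O(\eta)\bigr).$$
There are $O(\eta md)$ of them, and their lengths are bounded independently of $m$. Each may be moved by the translation lattice of the cusp.

Put $\lambda=(1+C'\eta)\,lmd/|\Theta|$. For each arc of length $\ell$ assigned to $w_j$, reserve a segment of $\lambda\beta(I_j)$ of length
$$\ell+C''(1+\eta\ell).$$
Choose $C''$ large in terms of $\delta$, then $C'$ large, and finally $m$ large. The reserved segments can then be chosen disjoint.

Replace the middle of each reserved segment by a nearby lattice translate of its arc, extended by 1 at both ends and traversed at the original speed. Interpolate linearly in the two margins.

The displacement is $O(1+\eta\ell)$. By the choice of $C''$, slopes change by a relative amount at most $\delta/4$. After division by $\lambda$, the displacement tends uniformly to zero as $m\to\infty$. By (P), the modified curve is $\lambda\widetilde\beta$ with $\widetilde\beta$ $\delta$-straight.

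**Step 3: span the curve.** Use the upper half-plane model for $\mathbb H^2$. At the point $(t,y)$, put $\psi=\lambda\widetilde\beta_{t-y,t+y}$, and define the isometric embedding
$$\Phi_{(t,y)}(t',y')=(\psi(t'),|\psi'|y').$$

Points at distance at most 1 give intervals of comparable length, contained in a common interval of comparable length. Straightness on that interval shows that $\Phi$ satisfies the planarity inequality with constant $O(\delta)$.

Let $\mathsf g$ be the geodesic with endpoints $\pm2$. We have $|\widetilde\beta(t)-tu|\le\delta|u|$ for all $t$. So along $\mathsf g$, the field is $O(\delta)$-close to
$$\phi_0(t,y)=(\lambda tu,\lambda|u|y).$$
Outside $\mathsf g$, replace the field by $\phi_0$ followed by a rotation through angle $\delta$ about $\phi_0(\mathsf g)$. Planarity remains $O(\delta)$.

The ideal boundary is now a closed curve in $E$. It consists of $\lambda\widetilde\beta([-2,2])$ and a circular arc of length at most $C\lambda|u|/\delta=O(\eta\lambda)$.

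**Step 4: truncate to a convex disc.** Consider this ideal boundary map for the unmodified curve $\beta$ and $\lambda=1$. In the disc model its speed is positive and piecewise smooth, with jumps by factors $1+O(\delta)$.

Choose a smooth function $\varrho$ on the closed disc, positive inside and zero on the boundary. Require its inward derivative to be within a factor 2 of that speed. Near $I_j$, require $\varrho=|w_j'|y$ in half-plane coordinates. Put
$$D=\{\varrho\ge1/\lambda\}.$$

As $\lambda\to\infty$, the curve $\partial D$ converges smoothly to the unit circle, so its hyperbolic curvature tends to 1. Thus $D$ is a convex disc for large $m$.

For $p\in\partial D$, the last Euclidean coordinate of $\Phi_p(p)$ lies in $[\frac14,4]$. Hence $\partial D$ has height at most $h_1+2$.

Over $I_j$, the boundary of $D$ is the horocycle $y=1/(\lambda|w_j'|)$. Over each inserted arc, the field is exactly the oriented vertical plane of the corresponding lift of $T$, and it sends this horocycle to level 1.

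The rest of $\partial D$ has length $O(\eta\lambda)$. It consists of the unused parts over the $I_j$, the part over $[-2,2]\setminus\bigcup I_j$, and the part over the circular arc. Each has length $O(\eta\lambda)$ by Lemma 13 and Steps 2 and 3.

**Step 5: glue.** Glue every horocyclic arc of the $m$ copies of $T_1$ to its place on one of the discs. The fields agree exactly along these arcs. Call the result $\Sigma$.

At each end of an arc, an angle zero meets an angle $\pi$. So $\partial\Sigma$ is $C^1$, and it consists of geodesic segments and convex arcs. It is therefore convex.

The horoballs are at mutual distance at least 2, so a unit segment crosses at most two gluing arcs. Hence $\Sigma$ is $O(\delta)$-planar. It is $h_0$-admissible for some $h_0$ depending only on $T$ and $h_1$.

We have
$$|\partial\Sigma|=O(\eta md),\qquad \operatorname{area}\Sigma\ge md\operatorname{area}T_0.$$
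A disc in $\mathbb H^2$ has area at most its perimeter. So the discs and quadrilaterals have total area at most $md(\ell_0+O(\eta))$. The rest of $\Sigma$ covers $T_0$ exactly $md$ times. For small $\eta$, this gives $\|\nu(\Sigma)-\nu_T\|\le\theta$. ∎

## 10. Sufficiency in Theorem 1

Let $\nu$ satisfy (1) and (2). By Lemma 2, it suffices to approximate $\nu$ by closed connected $\varepsilon$-planar surfaces with Zariski dense holonomy, for arbitrarily small $\varepsilon$.

**Reduction to finite sums.** Among the surfaces with $c_T>0$, choose finitely many whose boundary classes span all such classes. Discarding a small tail of (1) changes (2) by a small vector in that span. Correct this by slightly changing the chosen positive coefficients, and renormalize.

The classes $[\partial T]$ are integral. So we may also approximate the numbers $c_T/\operatorname{area}T$ by rationals while preserving (2).

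We may therefore assume that $\nu$ is a finite convex combination of measures of three kinds:

1. $\nu_Y$, with $Y\in\mathcal Y$;
2. $\nu_T$, with $T$ closed;
3. $\nu_T$, with $T$ a finite union as in Proposition 12.

**Construction.** Fix $\varepsilon,\theta>0$. Choose $h_0\ge h_*$ large enough for Proposition 12. Let $\delta$ and $K$ be given by Theorem 10, decreasing $\delta$ if necessary so that Lemma 11 applies. Put $\eta=\theta/K$.

For a measure of the first kind, apply Proposition 9(a) to $Y$, or to its orientation cover. The resulting closed planar surfaces are also planar surfaces in $M$. They can be taken $\delta$-planar, with measure arbitrarily close to $\nu_Y$. A surface of the second kind is already closed and $0$-planar. Apply Lemma 11 in these two cases, and Proposition 12 in the third.

Take disjoint copies of the resulting surfaces, in numbers chosen to approximate the coefficients of $\nu$. Their union $\Sigma$ is $h_0$-admissible and $\delta$-planar, and it satisfies $|\partial\Sigma|\le\eta\operatorname{area}\Sigma$. Its measure is as close to $\nu$ as we wish when $\theta$ is small.

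Theorem 10 gives a closed connected $\varepsilon$-planar surface $S$, with Zariski dense holonomy, such that $\|\nu(S)-\nu(\Sigma)\|\le\theta$. Let $\varepsilon,\theta\to0$ and apply Lemma 2. Together with Section 2, this proves Theorem 1. ∎
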